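\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{hypH}{Hypothesis (H)}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\A}{\mathbf A}
\newcommand{\Qbar}{\overline{\Q}}\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\cU}{\mathcal U}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\ord}{ord}
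\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\tr}{tr}
\newcommand{\Ad}{\mathrm{Ad}}

\title{Double zeros of symmetric cube $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that there are infinitely many elliptic curves over $\Q$, with distinct $j$-invariants, whose symmetric cube $L$-function vanishes to order at least two at the centre. The curves lie in the family $E_u$ attached to the plane quartics with $S_4$-symmetry, where the modified diagonal cycle is expected to force a central zero. We confirm this expectation for all but finitely many $u$ with $L(E_u,1)\neq0$. The proof pairs the modified diagonal against Hirzebruch--Zagier classes, using a reciprocity law that imposes no condition on the reduction of the curve at the coefficient prime.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

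Let $E/\Q$ be an elliptic curve without complex multiplication. Fix a prime $p$, let $T$ be the $p$-adic Tate module of $E$, and put
\[
M:=\Sym^3T(-1),\qquad W_E:=M\ot\Q_p .
\]
Then $W_E\simeq W_E^*(1)$. By Kim and Shahidi \cite{KS}, $L(\Sym^3E,s)$ is the $L$-function of a cuspidal representation of $\GL_4$. It is entire and has a functional equation with centre $s=2$, whose sign we denote by $\epsilon(\Sym^3E)$. The conjectures of Beilinson--Bloch and Bloch--Kato \cite{Bl,BK} assert that
\begin{equation}\tag{BK}
\ord_{s=2}L(\Sym^3E,s)\overset{?}{=}\dim_{\Q_p}\Sel(\Q,W_E),
\end{equation}
and that the Selmer group on the right is spanned by cycles on $E^3$.

Central zeros which are not forced by the sign are hard to produce. For $L(E,s)$ one obtains infinitely many by applying Kolyvagin's theorem to a family with a section \cite{GM}. For the symmetric cube, examples were found numerically by Buhler--Schoen--Top \cite{BST} and Martin--Watkins \cite{MW}, but to our knowledge it has remained open whether there are infinitely many. Our main result settles this question. For $u\in\Q\smallsetminus\{0,1,-3\}$, consider
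\[
E_u:\ (u+3)y^2=x(x-1)(x-u).
\]

\begin{thma}
There are $\gg H^2/(\log H)^4$ rational numbers $u$ of height at most $H$ such that $E_u$ has no complex multiplication, $\epsilon(\Sym^3E_u)=+1$, and
\[
\ord_{s=2}L(\Sym^3E_u,s)\geq2 .
\]
\end{thma}

The cube of $E_u$ is isogenous to the Jacobian of a plane quartic $C_u$, and the modified diagonal cycle of $C_u$ gives a class $z_u\in\Sel(\Q,W_{E_u})$. This family was studied in \cite{BST}. Shnidman and Sweeting \cite{SS} recently proved that the cycle has infinite order modulo algebraic equivalence for $100\%$ of $u$. They point out that $L(\Sym^3E_u,2)$ should therefore vanish, as it appears to do in all their computations. Theorem~A is deduced from the following result toward their prediction.

\begin{thmb}
For all but finitely many $u\in\Q\smallsetminus\{0,1,-3\}$ we have
\[
L(\Sym^3E_u,2)\cdot L(E_u,1)=0 .
\]
\end{thmb}

\begin{rem}
We do not prove the prediction of \cite{SS} when $L(E_u,1)=0$. To obtain Theorem~A, we find many $u$ with $\epsilon(\Sym^3E_u)=+1$ and $L(E_u,1)\ne0$. For this we combine a $2$-descent with prime values of linear forms, in the manner of \cite{KP,Zy}, and apply the rank zero $2$-converse theorem of the preprint \cite{OA} (see also \cite{BT}). Theorems~B and~C do not depend on that preprint.
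\end{rem}

For a \emph{fixed} prime $p$, the open image theorem of Cadoret and Tamagawa shows that $z_u\neq0$ for all but finitely many $u$ (Theorem~\ref{T:cycle}). We have no control on the exceptional set as $p$ varies. We therefore need a case of (BK) which is valid at one prime for almost all the $E_u$, whatever their reduction at that prime.

\begin{hypH}\hfill
\begin{itemize}
\item[(a)] $p\geq5$, and $\rho:G_\Q\to\GL(T)$ is surjective;
\item[(b)] $L(\Sym^3E,2)\cdot L(E,1)\neq0$.
\end{itemize}
\end{hypH}

\begin{thmc}
Under Hypothesis {\rm(H)}, we have $\Sel(\Q,W_E)=0$.
\end{thmc}

\begin{rem}
The rank zero case of (BK) for symmetric cubes has been studied by Wang \cite{Wa}, at primes of good reduction and under conditions on the level and the residual ramification; by Loeffler--Zerbes \cite{LZ}, for forms of level one; and by Peng \cite{Pe}, over CM fields and for large $p$. Sweeting \cite{Sw} treats representations of ${\rm GSp}_4$ with a local component of type IIa, which a symmetric cube lift does not have.
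\end{rem}

The proof of Theorem~C follows the level raising method of Bertolini and Darmon \cite{BD}. It uses the Hirzebruch--Zagier cycles of Y.~Liu \cite{LiuY}, who bounded Selmer groups attached to a pair of elliptic curves, one over $\Q$ and one over a real quadratic field $F$. We take the pair $(E,E_F)$, which his hypotheses exclude. The twisted triple product is then reducible and contains $W_E$, and we must determine on which summand the Hirzebruch--Zagier class ramifies. This is the content of our reciprocity law (Theorem~\ref{T:ERL}). To handle the local term at $p$ we pass to a limit over auxiliary primes and apply a theorem of T.~Liu \cite{LiuT}, a device also used in \cite{Sw}.

\subsection*{Notation and definitions}
Frobenius elements are arithmetic, $I_v$ is the inertia group at $v$, and $a_v=a_v(E)$. We put $\Ad:=\Sym^2T(-1)$. For $p\geq5$ we have $\Ad\simeq\Ad^*$ and $M\simeq M^*(1)$, and multiplication gives a map $T\ot\Ad\to M$. If $N$ is a $p$-primary Galois module unramified at $\ell\ne p$, we write
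\[
\partial_\ell:H^1(\Q,N)\longrightarrow H^1(I_\ell,N)^{\Frob_\ell}=N(-1)^{\Frob_\ell}
\]
for the restriction to inertia.

At every finite place, the kernel of monodromy on the Weil--Deligne representation of $W_E$ has weight $-1$ or $-4$. Hence $H^1(\Q_v,W_E)=0$ for $v\neq p$, and $H^1_f(\Q_p,W_E)=H^1_g(\Q_p,W_E)$ is its own annihilator under the Tate pairing \cite[\S3]{BK}. Thus $\Sel(\Q,W_E)$ consists of the classes which are unramified almost everywhere and de Rham at $p$. Abel--Jacobi images of homologically trivial cycles have these two properties \cite{NN}.

\section{Shimura curves and quaternionic surfaces}\label{S:geom}

\subsection{Shimura sets}
Let $F$ be a real quadratic field with character $\chi_F$, and let $B$ be a definite quaternion algebra over $\Q$ with maximal order $\cO_B$. Let $I\subset(B\ot F)^\times$ be the $\Q$-group of elements with rational reduced norm. Let $\mathbf U$ be the principal congruence subgroup of level $N_0\geq3$ in $(\widehat\cO_B\ot\cO_F)^\times$. The groups $U_0=\mathbf U\cap\widehat B^\times$ and $U=\mathbf U\cap I(\A_f)$ are neat, and there is a natural map of finite sets
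\[
\cS:=B^\times\backslash\widehat B^\times/U_0\longrightarrow
\cS_F:=I(\Q)\backslash I(\A_f)/U ,
\]
which we omit from the notation. Let $S$ be a finite set of primes containing $2$, $p$, the bad primes of $E$, and the primes dividing $N_0$ or ramified in $B$ or $F$.

\subsection{The Hirzebruch--Zagier morphism}
Let $\ell\notin S$ be inert in $F$. Let $B'$ be the indefinite quaternion algebra ramified at $\ell$ and at the primes where $B$ ramifies, and identify the finite adeles of $B$ and $B'$ away from $\ell$. The algebra $\mathbf B=B'\ot F$ is totally indefinite and has the same finite invariants as $B\ot F$, so its isomorphism class does not depend on $\ell$. Let $G\subset\mathbf B^\times$ be the group of elements with rational reduced norm.

Let $\cO$ be the maximal $\Z_{(\ell)}$-order of $B'$, and embed $\cO_{F,\ell}$ in $\cO_\ell=\cO\ot\Z_\ell$. Left multiplication by $F_\ell$ and right multiplication by $B'_\ell$ make $B'_\ell$ a simple right $\mathbf B_\ell$-module. The stabilizer of the lattice $\cO_\ell$ defines a maximal $\Z_{(\ell)}$-order $\cO'\supset\cO$ of $\mathbf B$.

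Let $\cX/\Z_{(\ell)}$ be the moduli scheme of abelian surfaces, up to prime-to-$\ell$ isogeny, with a special $\cO$-action and a $U_0^\ell$-level structure \cite{BC}. Let $\cY/\Z_{(\ell)}$ be the smooth PEL moduli scheme of abelian fourfolds with an $\cO'$-action, a prime-to-$\ell$ polarization given up to rational scalars, and a $U^\ell$-level structure \cite{KR,RZ}. Their generic fibres $X$ and $Y$ are the Shimura curve of $B'^\times$ and the Shimura surface of $G$. Following \cite{LiuY}, define
\[
j:\cX\longrightarrow\cY,\qquad A\longmapsto\cO'\ot_\cO A .
\]
By the choice of $\cO'$, the $\ell$-divisible group of $\cO'\ot_\cO A$ is Morita equivalent to $A[\ell^\infty]$, with its action restricted to $\cO_{F,\ell}$. The special condition on $A$ is thus the determinant condition of signature $(1,1)$. The level structure and the polarization class are induced from those of $A$. This class has a member of degree prime to $\ell$, because the $\cO_{F,\ell}$-linear polarizations of $A[\ell^\infty]$ are the multiples of a principal one and $F_\ell^\times=\ell^\Z\cO_{F,\ell}^\times$.

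\begin{lem}\label{L:finite}
As $\ell$ varies, only finitely many Shimura surfaces $Y$ occur.
\end{lem}
\begin{proof}
Identify all the algebras $\mathbf B$ with a fixed one. By the Skolem--Noether theorem, the groups $\mathbf U^\ell\cO'^\times_\ell$ are conjugate in $\widehat{\mathbf B}^\times$. By the finiteness of class numbers they fall into finitely many $\mathbf B^\times$-conjugacy classes. There are also only finitely many Shimura data on $G$ of the given type.
\end{proof}

For each of these surfaces we fix a smooth projective compactification $\overline Y$. We enlarge $S$ so that $\overline Y$ extends to a smooth projective compactification $\overline\cY$ of the moduli scheme over $\Z[1/S]$, with a relative normal crossings boundary. The components of $Y(\mathbf C)$ are quotients by irreducible lattices in $\SL_2(\mathbf R)^2$, so $b_1(\overline Y)=b_3(\overline Y)=0$. We fix an integer $m\geq1$ which kills $H^3(\overline Y_{\Qbar},\Z_p)$ for all of them.

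\subsection{The special fibres}
Let $\varphi$ and $\Phi$ be $\Z$-valued functions on
\[
B^\times\backslash\widehat B^\times/\widehat\Q^\times U_0
\quad\text{and}\quad
(B\ot F)^\times\backslash(\widehat B\ot F)^\times/\widehat F^\times\mathbf U
\]
respectively. We view them as functions on $\cS$ and $\cS_F$, and write $T_\ell$ and $T_{\ell\cO_F}$ for their Hecke operators at $\ell$.

\begin{prop}\label{P:fibre}
Over $\overline{\mathbf F}_\ell$ the following statements hold, compatibly with the Hecke operators away from $\ell$.
\begin{enumerate}
\item The scheme $\cX$ is regular and semistable, and its special fibre is a union of projective lines $C_{i,s}$ indexed by $(i,s)\in\Z/2\times\cS$. The Laplacian of the dual graph sends the function $(i,s)\mapsto\varphi(s)$ to $(T_\ell-\ell-1)\varphi$. Some central Hecke operator acts on the dual graph as $\Frob_\ell^2$ does.
\item The supersingular locus of $\cY$ is a union of projective lines $D_{i,s}$ indexed by $\Z/2\times\cS_F$. The divisor $Z_\Phi=\sum_{i,s}\Phi(s)D_{i,s}$ satisfies
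\[
(D_{i,s}\cdot Z_\Phi)=(T_{\ell\cO_F}\Phi)(s)-2\ell\,\Phi(s).
\]
\item The morphism $j$ maps $C_{i,s}$ isomorphically onto $D_{i,s}$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is the theorem of \v Cerednik and Drinfeld \cite{BC}, and the description of the supersingular locus in (2) is in \cite[\S4]{KR}. We recall both in order to compare them.

Take a point $A_0\in\cX(\overline{\mathbf F}_\ell)$ and its image $j(A_0)$ as base points for the uniformizations of \cite[Ch.~6]{RZ}. Their groups of self-quasi-isogenies are $B^\times\subset I(\Q)$. The map $j$ is then induced by the inclusion $\widehat B^{\ell,\times}\subset I(\A_f^\ell)$ and by the map of Rapoport--Zink spaces which restricts an $\cO_\ell$-action to $\cO_{F,\ell}$. Write $\cO_\ell=\cO_{F,\ell}[\Pi]$, where $\Pi^2=\ell$ and $\Pi$ normalizes $\cO_{F,\ell}$. The map of Rapoport--Zink spaces is the inclusion of the closed locus where the quasi-endomorphism $\Pi$ is integral.

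Let $\mathbb M=\mathbb M_0\oplus\mathbb M_1$ be the Dieudonn\'e module of a point, graded by the $\cO_{F,\ell}$-action. In the larger space, a component is obtained by fixing an index $i$ and a lattice $\mathbb M_i$ with $\mathsf V^2\mathbb M_i=\ell\mathbb M_i$, and letting the line $\mathsf V\mathbb M_{i+1}/\ell\mathbb M_i$ vary. Such an $\mathbb M_i$ is spanned by an $\cO_{F,\ell}$-lattice $\Lambda$ of vectors fixed by $\ell\mathsf V^{-2}$. We use $\mathsf V$ to identify the spaces of fixed vectors in the two degrees. The component $(i,\Lambda)$ meets $\ell^2+1$ others, transversally. They have index $i+1$ and correspond to the neighbours of $\Lambda$ in the Bruhat--Tits tree. The two Hodge line bundles have degrees $-1$ and $\ell$ on a component $D$. By Kodaira--Spencer the canonical class has degree $2\ell-2$ on $D$, so $(D\cdot D)=-2\ell$ by adjunction. This gives the formula in (2).

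The components of Drinfeld's space are obtained in the same way from the lattices with $\Pi\mathbb M_i=\mathsf V\mathbb M_i$. These are spanned by $\Z_\ell$-lattices $\Lambda_0$ of vectors fixed by $\Pi\mathsf V^{-1}$. Since $(\Pi\mathsf V^{-1})^2=\ell\mathsf V^{-2}$, the closed immersion above sends $(i,\Lambda_0)$ onto $(i,\Lambda_0\ot\cO_{F,\ell})$. The levels are neat, so (3) follows.
\end{proof}

\section{Twisted triple product periods}\label{S:periods}

Let $\pi$ be the automorphic representation attached to $E$, and let $\pi_F$ be its base change to $F$. It is cuspidal because $E$ has no complex multiplication.

\begin{prop}\label{P:period}
Assume {\rm(H)}. We can choose $F\neq\Q(\sqrt p)$, $B$ and $N_0$, and $\Z$-valued forms $\varphi$ and $\Phi$ in the Jacquet--Langlands transfers of $\pi$ and $\pi_F$, such that
\[
P:=\sum_{s\in\cS}\varphi(s)\Phi(s)\neq0 .
\]
\end{prop}

\begin{proof}
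The root number of $E$ is $+1$. By \cite[Thm.~B]{FH} there are infinitely many real quadratic fields $F$, split at the bad primes of $E$, with $L(E,\chi_F,1)\neq0$. Choose one other than $\Q(\sqrt p)$. The Asai transfer of $\pi_F$ is $\Sym^2\pi\boxplus\chi_F$. Hence the central value of the twisted triple product $L$-function of $\pi\boxtimes\pi_F$ is a nonzero multiple of
\[
L(\Sym^3E,2)\,L(E,1)\,L(E,\chi_F,1)\neq0 .
\]
By \cite[Thm.~1.1]{PSP} (see also \cite{Ic}), this nonvanishing implies that, for some quaternion algebra $B/\Q$, integration over $\A^\times B^\times\backslash B_\A^\times$ is a nonzero functional on the transfer of $\pi\boxtimes\pi_F$. Three discrete series of weight $2$ have no $\GL_2(\mathbf R)$-invariant trilinear form \cite{Pr}. So $B$ is definite, and the transfers are trivial at infinity. Their Hecke eigenvalues are rational, so they are spanned by $\Z$-valued functions. For $N_0$ sufficiently divisible, the integral of $\varphi\Phi$ is a nonzero multiple of $P$.
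\end{proof}

\section{Modified diagonal cycles}

\subsection{Definitions}
Over $\cU=\mathbf P^1_\Q\smallsetminus\{0,1,-3,\infty\}$ consider the smooth quartic
\[
C_u:\ x^4+y^4+z^4=(u+1)(x^2y^2+y^2z^2+z^2x^2).
\]
This is the family of \cite{BST,SS}, with parameter $t=1-u$ in the notation of \cite{SS}. Signed permutations of the coordinates give an action of $S_4$. The action on differentials is the absolutely irreducible rational representation $\tau$ of dimension $3$ and determinant $1$.

The involution $z\mapsto-z$ fixes a line in $\tau$, and the quotient of $C_u$ by it is
\[
w^2=(u+3)\bigl((u-1)(x^4+y^4)+2(u+1)x^2y^2\bigr).
\]
The Jacobian of $w^2=\alpha(x^4+y^4)+\beta x^2y^2$ is $y^2=x(x-\beta+2\alpha)(x-\beta-2\alpha)$, which in our case is $E_u$. Therefore $H^1(C_{u,\Qbar},\Q_p(1))\simeq V\ot\tau$, where $V=V_pE_u$. From the decomposition
\[
\wedge^3(V\ot\tau)=\Sym^3V\ \oplus\ \bigl(V(1)\ot{\rm End}^0\tau\bigr)
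\]
we get $\bigl(\wedge^3H^1(C_{u,\Qbar},\Q_p)(2)\bigr)^{S_4}\simeq W_{E_u}$.

Let $\Delta_u\in{\rm CH}^2(C_u^3)\ot\Q$ be the modified diagonal \cite{GS} based at one quarter of the canonical class. It is homologically trivial and $S_4$-invariant, and its Abel--Jacobi image has coefficients in $\wedge^3H^1(2)$ \cite[\S5]{Zh}. This image is thus a class
\[
z_u\in\Sel(\Q,W_{E_u}).
\]

\subsection{Nonvanishing}
We use two known results. The first is that $z_u\neq0$ for at least one $u\in\cU(\Q)$ and one prime $p$. This goes back to Bloch \cite{Bl} for the Fermat quartic $u=-1$. It is also shown, for $100\%$ of $u$ and a prime depending on $u$, in the proof of \cite[Thm.~B]{SS}.

The second is \cite[Thm.~1.1]{CT}. Let $r$ be a $p$-adic representation of $\pi_1(\cU)$, and suppose that the image of the geometric fundamental group has perfect Lie algebra. Then for all but finitely many $u\in\cU(\Q)$, the image of the specialization of $r$ at $u$ is open in the image of $r$.

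\begin{thm}\label{T:cycle}
For each prime $p$, we have $z_u\neq0$ for all but finitely many $u\in\cU(\Q)$.
\end{thm}

\begin{proof}
Let $\mathcal V$ and $\mathcal W$ be the local systems on $\cU$ with fibres $V_pE_u$ and $W_{E_u}$. The relative modified diagonal defines a class $\mathbf z\in H^1(\cU,\mathcal W)$ which specializes to the $z_u$. The geometric monodromy of $\mathcal V$ is open in $\SL_2(\Q_p)$, so $\mathcal W$ has no geometric invariants. Hence $\mathbf z$ vanishes if and only if its restriction to $\cU_{\Qbar}$ does. That restriction comes from the Betti class of the same cycle, which has rational coefficients and does not depend on $p$. By the first result above, it is nonzero for every $p$.

Let $\mathcal E$ be the extension of $\Q_p$ by $\mathcal W$ with class $\mathbf z$, and put $r=\mathcal V\oplus\mathcal E$. An open subgroup of $\SL_2(\Z_p)$ has no continuous $H^1$ with coefficients in $\Sym^3\Q_p^2$. The geometric Lie algebra of $r$ is therefore an extension of $\mathfrak{sl}_2$ by a nonzero submodule of $\Sym^3\Q_p^2$, hence by all of it. It is perfect and has dimension $7$. If $z_u=0$, the specialization of $r$ at $u$ has image of dimension at most $4$. By \cite{CT} this happens for only finitely many $u$.
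\end{proof}

\section{Explicit reciprocity law}

In this section we assume (H) and fix the data of Proposition~\ref{P:period}.

\begin{defn}
A prime $\ell\notin S$ is \emph{$n$-admissible} if it is inert in $F$ and $T/p^n$ has a basis $e_1,e_2$ with $\Frob_\ell e_1=2e_1$ and $\Frob_\ell e_2=e_2$.
\end{defn}

For such a prime we have $\ell\equiv2$ and $a_\ell\equiv3\pmod{p^n}$. Put $R=\Z/p^n$. Since $p\geq5$, the invariants of $\Frob_\ell$ on $T(-1)/p^n$, on $\Ad/p^n$ and on $M(-1)/p^n$ are free of rank one over $R$. With Tate twists suppressed, they are generated by $e_1$, $e_1e_2$ and $e_1^2e_2$ respectively.

\subsection{The cohomology of the surfaces}
Put $\mathcal H=H^2(\overline Y_{\Qbar},\Z_p(1))$. For $\ell\notin S$ we identify it with the cohomology of the geometric special fibre of $\overline\cY$.

\begin{lem}\label{L:surface}
There are an integer $\nu_0\geq0$ and finitely many $G_\Q$-maps $\xi_k:\mathcal H\to\Ad$, depending only on $\overline Y$ and $E$, with the following property. Let $\ell$ be an inert prime giving rise to $Y$, and let $y\in\mathcal H$ be fixed by $\Frob_\ell$ modulo $p^n$. Then $p^{\nu_0}(y\cdot Z_\Phi)$ lies in the ideal generated by $p^n$ and the coordinates of the $\xi_k(y)$.
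\end{lem}

\begin{proof}
For $v\notin S$, the spherical Hecke algebra of $G(\Q_v)$ is a subalgebra of that of $\GL_2(F\ot\Q_v)$. Let $\mathcal H_\pi\subset H^2_c(Y_{\Qbar},\Q_p(1))$ be the space of classes on which almost all of these algebras act as they do on $\pi_F$. It does not depend on $\ell$, and it contains the class of $Z_\Phi$.

The surface $Y$ is open and closed in a Shimura variety for $\mathbf B^\times$. The non-cuspidal cohomology of the latter has non-tempered Hecke eigenvalues. A cuspidal representation contributes copies of its Asai Galois representation \cite{BL,Re}, and the Galois action is semisimple \cite{Ne}. The Asai representation of the $L$-group factors through ${}^LG$, so it is determined by the Hecke eigenvalues for $G$. It follows that $\mathcal H_\pi$ is a direct sum of copies of $\Ad\ot\Q_p$ and $\Q_p(\chi_F)$.

We can therefore choose finitely many $G_\Q$-maps $\Ad\to\mathcal H$ and $\Z_p(\chi_F)\to\mathcal H$, and an integer $\nu_0$, such that the sum of the images contains $p^{\nu_0}Z$ for every $Z\in\mathcal H$ coming rationally from $\mathcal H_\pi$. Let the $\xi_k$ be the transposes of the maps of the first kind. Since $\chi_F(\ell)=-1$, the class $y$ is orthogonal modulo $p^n$ to the images of the maps of the second kind. The lemma follows.
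\end{proof}

By Lemma~\ref{L:finite}, we may take the same $\nu_0$ for all $\ell$.

\subsection{Level raising}
Let $\ell$ be $n$-admissible, and put $J={\rm Pic}^0(X)$ and $K=\Q_\ell^{\rm ur}$. Let $\Psi$ be the $p$-part of the component group of $J$ at $\ell$. Raynaud's description presents $\Psi$ as the group of $\Z_p$-combinations of the $C_{i,s}$ with degree zero on each connected component, modulo the image of the Laplacian. Since $a_\ell\equiv\ell+1\pmod{p^n}$, Proposition~\ref{P:fibre}(1) shows that $C_{i,s}\mapsto\varphi(s)$ defines a homomorphism
\[
\lambda:\Psi\longrightarrow R .
\]

\begin{lem}\label{L:raise}
There is a $G_\Q$-map $\beta:T_pJ\to T/p^n$ such that the composite
\[
J(K)\xrightarrow{\rm Kummer}H^1(I_\ell,T_pJ)\xrightarrow{\ \beta\ }T(-1)/p^n
\]
sends a point with image $\psi\in\Psi$ to $\lambda(\psi)e_1$.
\end{lem}

\begin{proof}
Let $\mathcal I$ be the ideal of the Hecke algebra generated by $p^n$, by $T_v-a_v$ for $v\notin S\cup\{\ell\}$, and by $\delta-1$ for all central operators $\delta$. Then $\lambda$ factors through $\Psi/\mathcal I\Psi$. Put $Q=T_pJ/\mathcal I\,T_pJ$.

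We first determine $Q$ by the argument of \cite{BLR}. Let $x\mapsto x^*$ be the anti-involution of $R[G_\Q]$ given by $g^*=\det\rho(g)\,g^{-1}$. By the Eichler--Shimura relation and Chebotarev's theorem, $x+x^*$ acts on $Q$ as $\tr\rho(x)$. Suppose that $\rho(x)=0$ in $M_2(R)$, and that $h\in G_\Q$ has $\tr\rho(h)=0$. On $Q$ we then have
\[
-hx=(hx)^*=x^*h^*=xh .
\]
By (H)(a) there are $h_1,h_2$ such that $h_1$, $h_2$ and $h_1h_2$ all have trace zero. Thus $x$ both commutes and anticommutes with $h_1h_2$, and so it acts as zero. Hence $Q$ is a module over $M_2(R)$. That is, $Q\simeq T\ot Q_0$ for an $R$-module $Q_0$ with trivial Galois action.

The reduction of $J$ at $\ell$ is totally toric. By \cite[Exp.~IX, \S11]{SGA7}, the Kummer map gives an exact sequence
\[
0\longrightarrow\Psi\longrightarrow H^1(I_\ell,T_pJ)\longrightarrow\Xi\ot\Z_p(-1)\longrightarrow0,
\]
where $\Xi$ is the first homology of the dual graph. Choose a central operator $\delta$ such that $\theta=\delta\Frob_\ell^2$ acts trivially on the graph. Then $\theta$ acts as $1$ on the left term and as $\ell^{-2}\not\equiv1\pmod p$ on the right term. So $\Psi$ is the fixed part of $\theta$, and it is a Hecke-stable direct summand. The functor $H^1(I_\ell,-)$ is right exact, so reduction modulo $\mathcal I$ gives
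\[
\Psi/\mathcal I\Psi\simeq Q(-1)^{\theta=1}=e_1\ot Q_0 .
\]
Thus $\lambda$ defines a map $\mu:Q_0\to R$, and we take $\beta=1\ot\mu$.
\end{proof}

\subsection{Hirzebruch--Zagier classes}
The geometric components of $X$ are defined over an abelian field which depends only on $U_0$. Fix a prime $q\notin S$ which splits completely in this field and in $F$. The correspondence $t=T_q-q-1$ has degree zero on each component, so it defines a morphism $\iota:X\to J$. Note that $a_q-q-1\neq0$.

Let $\mathbf c\in H^1(X,T_pJ)$ be the pullback under $\iota$ of the $T_pJ$-torsor formed by the isogenies $[p^k]:J\to J$. The class $m\,j_*\mathbf c\in H^3(\overline Y,T_pJ(1))$ vanishes over $\Qbar$ by the choice of $m$. The Hochschild--Serre spectral sequence therefore attaches to it a class
\[
\boldsymbol\kappa\in H^1(\Q,T_pJ\ot\mathcal H).
\]
Up to sign, $\mathbf c$ is the image of the cycle class of $t$ in the Leray spectral sequence of the first projection $X\times X\to X$. Hence, after inverting $p$, the class $\boldsymbol\kappa$ is $\pm m$ times a K\"unneth component of the Abel--Jacobi image of the homologically trivial cycle $(j\times1)_*t$ on $\overline Y\times X$. In particular it is de Rham at $p$.

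Put
\[
\nu:=\nu_0+\ord_p\bigl(m(a_q-q-1)P\bigr).
\]
This integer is independent of $n$ and $\ell$.

\begin{thm}\label{T:ERL}
Let $n>\nu$, and let $\ell$ be $n$-admissible. There is a class $\kappa\in H^1(\Q,M/p^n)$ such that:
\begin{enumerate}
\item $\kappa$ is the image, under a $G_\Q$-map $T_pJ\ot\Ad\to M/p^n$, of a class which is de Rham at $p$;
\item $\kappa$ is unramified outside $S\cup\{\ell\}$;
\item $\partial_\ell\kappa=\gamma\,e_1^2e_2$ with $\gamma\not\equiv0\pmod{p^{\nu+1}}$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $c=\beta(\mathbf c)\in H^1(X,T/p^n)$. Over $K$ the coefficients are constant. The residue of $c$ along $C_{i,s}$ can be computed by restricting $c$ to a point $x\in X(K)$ which reduces to a smooth point of $C_{i,s}$. This restriction is the image under $\beta$ of the Kummer class of $\iota(x)$. By Lemma~\ref{L:raise}, the residue is $(a_q-q-1)\varphi(s)e_1$.

The schemes $\cX$ and $\overline\cY$ are regular and $j$ is proper, so residues commute with $j_*$. By Proposition~\ref{P:fibre}(3), the residue of $m\,j_*c$ along the special fibre of $\overline\cY$ is $e_1\ot y$, where
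\[
y:=m(a_q-q-1)\sum_{i\in\Z/2}\ \sum_{s\in\cS}\varphi(s)\,[D_{i,s}]\in\mathcal H .
\]
Since $\overline\cY$ is smooth and proper, every class on $\overline Y_K$ is uniquely of the form $\eta_0+(\ell)\cup\eta_1$, where $\eta_0,\eta_1$ extend to $\overline\cY_{\cO_K}$ and $(\ell)$ is the Kummer class of $\ell$. Its residue is $\eta_1$. If the class is geometrically trivial, then $\eta_0=0$, and $\eta_1$ is also its Hochschild--Serre image, up to sign. Therefore
\begin{equ*}
\end{equ*}
\begin{equation}\label{E:res}
\partial_\ell\bigl((\beta\ot1)\boldsymbol\kappa\bigr)=\pm\,e_1\ot y
\quad\text{in }(T(-1)\ot\mathcal H)/p^n .
\end{equation}
The left side and $e_1$ are fixed by $\Frob_\ell$, so $y$ is fixed modulo $p^n$.

The eigenvalue of $T_{\ell\cO_F}$ on $\Phi$ is $a_\ell^2-2\ell$. Proposition~\ref{P:fibre}(2) thus gives
\[
(y\cdot Z_\Phi)=2m(a_q-q-1)(a_\ell^2-4\ell)\,P ,
\]
and $a_\ell^2-4\ell\equiv1\pmod{p^n}$. By Lemma~\ref{L:surface}, some $\xi_k(y)$ is nonzero modulo $p^{\nu+1}$. Being fixed by $\Frob_\ell$, its reduction modulo $p^n$ is a multiple of $e_1e_2$.

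Let $\kappa$ be the image of $(1\ot\xi_k)\boldsymbol\kappa$ under
\[
T_pJ\ot\Ad\xrightarrow{\beta\ot1}(T\ot\Ad)/p^n\longrightarrow M/p^n .
\]
Then (1) holds by construction, and (3) follows from \eqref{E:res}. If $v\notin S\cup\{\ell\}$, the module $T_pJ\ot\Ad$ is torsion-free, unramified at $v$, and pure of weight $-1$. So $H^1(I_v,T_pJ\ot\Ad)^{\Frob_v}=0$, which gives (2).
\end{proof}

\section{The arithmetic applications}

We now deduce Theorems~A and~B from Theorem~C, whose proof is completed in \S\ref{S:Koly}.

\subsection{Vanishing in the family}
\begin{proof}[Proof of Theorem B]
Take $p=23$. Every proper subgroup of $\GL_2(\mathbf F_{23})$ with surjective determinant defines a modular curve of genus at least $2$. By Faltings' theorem, the representation on $E_u[p]$ is surjective for all but finitely many $u$, and then so is the representation on $T_pE_u$. By Theorem~\ref{T:cycle}, $\Sel(\Q,W_{E_u})\neq0$ for all but finitely many $u$. For $u$ outside these two finite sets, Theorem~C shows that (H)(b) fails.
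\end{proof}

\subsection{A descent}
Let $a,b,c,r$ be primes greater than $13$ such that
\begin{equation}\label{E:primes}
\begin{gathered}
c=16a+b,\qquad d:=3b-16a=13r,\qquad r\equiv1\pmod{12},\\
b\text{ and }r\text{ are not squares modulo }13 .
\end{gathered}
\end{equation}
These conditions imply that $a\equiv2\pmod3$ and $b\equiv c\equiv3\pmod4$, and that the four primes are distinct. For $u=-16a/b$, the curve $E=E_u$ is
\[
y^2=(x-x_1)(x-x_2)(x-x_3),\qquad x_1=0,\quad x_2=-16ad,\quad x_3=bd ,
\]
and $x_3-x_2=cd$.

\begin{lem}\label{L:sign}
The curve $E$ has no complex multiplication, and $\epsilon(\Sym^3E)=+1$.
\end{lem}

\begin{proof}
Since $bd\equiv3\pmod4$, the substitution $(x,y)\mapsto(4x,8y+4x)$ gives an integral model with discriminant $(abc)^2d^6$. The reduction is multiplicative at $a$, $b$ and $c$, so there is no complex multiplication. We have
\[
x_1-x_3\equiv-3b^2\ (\mathrm{mod}\ a),\qquad
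x_1-x_2\equiv-(16a)^2\ (\mathrm{mod}\ b),\qquad
x_3-x_1\equiv4b^2\ (\mathrm{mod}\ c).
\]
So the reduction is non-split at $a$ and $b$, and split at $c$. At a multiplicative prime $v$, the local sign of $\Sym^3E$ is $(-a_v)^3$. At $13$ and $r$, the representation $W_E$ is a quadratic twist of an unramified symplectic representation of dimension $4$, and its sign is $+1$. The sign at infinity is $i^4\cdot i^2=-1$. The product of these signs is $+1$.
\end{proof}

\begin{prop}\label{P:descent}
The $2$-Selmer group of $E$ is the image of $E[2]$.
\end{prop}

\begin{proof}
A Selmer class is a triple $w=(w_1,w_2,w_3)$ of square-free integers with square product. Locally, $w_i$ has the square class of $x-x_i$ for some point $(x,y)$. The points of order $2$ give
\[
(-ab,\ ad,\ -bd),\qquad(-ad,\ ac,\ -cd),\qquad(bd,\ cd,\ bc).
\]
No odd prime of good reduction divides any $w_i$. We list the other local conditions that we need.

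(i) \emph{The prime $2$.} We claim that the $w_i$ are odd and that $w_3\equiv1\pmod4$. If $\ord_2x\leq1$, then $1-x_2/x$ is a square, hence so is $x-x_3$. As $x_3\equiv3\pmod4$, this forces $\ord_2x$ to be even. If $\ord_2x\geq2$, then $x-x_3\equiv1\pmod4$, and $1-x_2/x$ lies in the same square class. This rules out $\ord_2x=3$ and odd values $\ord_2x\geq5$.

(ii) \emph{The primes $v=a,b,c$.} Here exactly one difference $x_i-x_j$ is divisible by $v$, and it has valuation $1$. Let $k$ be the third index. If $x\equiv x_i\pmod v$, then $v$ divides $w_i$ and $w_j$, and $w_k$ has the square class of $x_i-x_k$. Otherwise $v$ divides none of $w_1,w_2,w_3$, and $w_k$ is a square at $v$.

(iii) \emph{The primes $v=13,r$.} The local image has order $4$, and comparing valuations shows that it is the image of $E[2]$. Both $-1$ and $3$ are squares modulo $v$, while $16a\equiv3b$ and $c\equiv4b$. So $a$, $b$ and $c$ lie in one square class at $v$. At $13$ this is also the class of $r$. Hence the local image at $13$ consists of triples of powers of $13$.

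After multiplying by a torsion class, we may assume that $w$ is trivial at $r$. By (i) and (ii),
\[
w=\bigl(\pm13^{k_1}a^{f}b^{g},\ \pm13^{k_2}a^{f}c^{h},\ \pm13^{k_3}b^{g}c^{h}\bigr),
\]
with exponents in $\{0,1\}$. The condition at $13$ gives $f=g=h$. Since $13$ is not a square modulo $r$, triviality at $r$ then gives $k_1=k_2=k_3=0$. By (i) we have $w_3=(bc)^f$, which is a square modulo $a$. As $x_1-x_3$ is not a square modulo $a$, condition (ii) gives $f=0$. Thus $w=(\eta,\eta,1)$ with $\eta=\pm1$. Finally, $w_2$ is a square modulo $b$ by (ii), so $\eta=1$.
\end{proof}

\subsection{Double zeros}
We use the following theorem from \cite{OA}: if $E/\Q$ has a rational point of order $2$ and its $2^\infty$-Selmer group has corank zero, then $L(E,1)\neq0$.

\begin{proof}[Proof of Theorem A]
Consider the affine forms in $(x,y)\in\Z^2$ given by
\begin{align*}
a&=71+468x,& b&=539+156(16x+13y),\\
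r&=37+468y,& c&=1675+156(64x+13y).
\end{align*}
They satisfy the equations and congruences in \eqref{E:primes}. Their linear parts are pairwise non-proportional, so the system has complexity at most $2$. Their values are prime to $2\cdot3\cdot13$. Modulo any other prime $v$, their zeros lie on at most four lines, which do not cover $\mathbf F_v^2$. By Green and Tao \cite[Cor.~1.7]{GT}, the Hardy--Littlewood asymptotic holds for such a system. So all four values are prime for $\gg H^2/(\log H)^4$ pairs with $1\leq x,y\leq H$.

These pairs give distinct numbers $u=-16a/b$ of height $O(H)$. For each of them, Proposition~\ref{P:descent} and \cite{OA} show that $L(E_u,1)\neq0$. By Theorem~B, we have $L(\Sym^3E_u,2)=0$ with finitely many exceptions. The order of vanishing is even by Lemma~\ref{L:sign}.
\end{proof}

\section{Kolyvagin's method for the symmetric cube}\label{S:Koly}

We assume (H) again, and write $J_\ell$ for the Jacobian attached to an admissible prime $\ell$.

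\subsection{The local condition at $p$}
We recall the main theorem of \cite{LiuT}. Let $L/\Q_p$ be finite, and let $N$ be a lattice in a $p$-adic representation of $G_L$. Suppose that every $N/p^k$ is a quotient of a lattice in a semistable representation with Hodge--Tate weights in a fixed interval. Then $N\ot\Q_p$ is semistable.

\begin{lem}\label{L:limit}
For each $n>\nu$, let $\ell_n$ be $n$-admissible and let $\kappa_n$ be given by Theorem~\ref{T:ERL}. There is a de Rham class $\kappa_\infty\in H^1(\Q_p,M)$ such that, for every $k$, infinitely many $\kappa_n$ have the same image as $\kappa_\infty$ in $H^1(\Q_p,M/p^k)$.
\end{lem}

\begin{proof}
The groups $H^1(\Q_p,M/p^k)$ are finite, so a diagonal argument produces a limit point $\kappa_\infty$. We must show that it is de Rham.

The curves $X$ all have the same level at $p$, so only finitely many inertial types at $p$ occur in their cohomology. By local-global compatibility \cite{Ca}, there is one finite extension $L/\Q_p$ over which $E$ and all the $J_\ell$ are semistable.

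Let $\mathcal E_n$ be the extension of $\Z_p$ by $T_pJ_{\ell_n}\ot\Ad$ provided by Theorem~\ref{T:ERL}(1). A de Rham extension of semistable representations is semistable \cite{Be}. So $\mathcal E_n\ot\Q_p$ is semistable over $L$, with Hodge--Tate weights in $[-1,2]$. Let $\mathcal E_\infty$ be the extension of $\Z_p$ by $M$ with class $\kappa_\infty$. For each $k$ and a suitable $n$, the module $\mathcal E_\infty/p^k$ is obtained from $\mathcal E_n$ by pushing out to $M/p^k$ and reducing modulo $p^k$. It is therefore a quotient of $\mathcal E_n\oplus M$. By \cite{LiuT}, $\mathcal E_\infty\ot\Q_p$ is semistable over $L$, and hence de Rham.
\end{proof}

\subsection{Proof of Theorem C}
Suppose that $\Sel(\Q,W_E)\neq0$. A nonzero element has a multiple represented by a cocycle $z:G_\Q\to M$. This cocycle is unramified outside $S$, because $M(-1)^{\Frob_v}=0$ for $v\notin S$. The groups $H^1(\Q_v,M)$ are finite for $v\neq p$, so after a further multiplication we may assume that $z$ is locally trivial at every $v\in S\smallsetminus\{p\}$.

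Put $\Omega=F(E[p^\infty])$. By (H)(a) and the choice of $F$,
\[
\Gal(\Omega/\Q)=\GL_2(\Z_p)\times\Gal(F/\Q).
\]
The central element $-1$ acts on $M$ as $-1$, so $H^1(\Omega/\Q,M)=0$. Thus $z|_{G_\Omega}$ is a nonzero equivariant homomorphism, and its image spans the irreducible representation $W_E$.

Choose $\sigma\in G_\Q$ which is nontrivial on $F$ and acts on $T$ as ${\rm diag}(2,1)$. Its eigenvalues on $M$ are $4,2,1,\frac12$, so $M/(\sigma-1)M\simeq\Z_p$. For $h\in G_\Omega$ we have $z(h\sigma)=z(h)+z(\sigma)$. After replacing $\sigma$ by a suitable $h\sigma$, the image of $z(\sigma)$ in $M/(\sigma-1)M$ is nonzero. Let $\nu'$ be its valuation.

For each $n>\nu$, Chebotarev's theorem gives a prime $\ell_n\notin S$ whose Frobenius agrees with $\sigma$ on the field cut out by $F$, by $T/p^n$, and by $z$ modulo $p^n$. This prime is $n$-admissible. Let $\kappa_n$ and $\kappa_\infty$ be as in Lemma~\ref{L:limit}. Put $k=\nu+\nu'+1$, and choose $n\geq k$ such that $\kappa_n$ and $\kappa_\infty$ have the same image in $H^1(\Q_p,M/p^k)$. Global reciprocity gives
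\[
\sum_v\langle z,\kappa_n\rangle_v=0\quad\text{in }\Z/p^n .
\]
The terms at infinity and at $v\in S\smallsetminus\{p\}$ vanish. So do the terms at $v\notin S\cup\{\ell_n\}$, where both classes are unramified. The term at $p$ is congruent modulo $p^k$ to $\langle z,\kappa_\infty\rangle_p$, which is zero because both classes are de Rham. Hence
\[
\langle z,\kappa_n\rangle_{\ell_n}\equiv0\pmod{p^k}.
\]
On the other hand, the Tate pairing at $\ell_n$ is a perfect pairing between the unramified subgroup $M/(p^n,\sigma-1)M$ and the singular quotient $(M(-1)/p^n)^{\sigma}$. Both are free of rank one over $\Z/p^n$. The class $z$ has valuation $\nu'$ in the first. By Theorem~\ref{T:ERL}(3), $\partial_{\ell_n}\kappa_n$ has valuation at most $\nu$ in the second. Their pairing therefore has valuation at most $\nu+\nu'<k$, a contradiction. \qed

\end{document}
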